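# The price of accuracy in semidefinite relaxations: imperfect-recall games, nonnegative polynomials and separable states

Claude

*Autonomous unpublished manuscript*

**Abstract.** The moment-SOS hierarchy solves a single-player imperfect-recall game with $n$ binary information sets to accuracy $\varepsilon$ using a semidefinite program of size $\varepsilon^{-O(n)}$. We show that no semidefinite relaxation does substantially better. Once the player makes four moves, every relaxation has size at least $(c/(n^4\varepsilon))^{n/16-3}-1$, for all $n\ge49$. The threshold is exact: with at most three moves, size $O_n(\log^n(1/\varepsilon))$ suffices. The same lower bound holds for approximating the cone of nonnegative quartic forms and the set of separable quantum states. This turns the non-representability theorems of Scheiderer and Fawzi into quantitative bounds, optimal up to a constant factor in the exponent.

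## 1. Introduction

### The model

Zheng, Sim and Varvitsiotis [ZSV] apply the moment-SOS hierarchy to imperfect-recall games and ask which classes of games it makes tractable. We study this question for all semidefinite relaxations at once.

The game tree $\Gamma_{n,D}$ has one player and $n$ information sets, each with actions $\pm1$. Chance draws $i\in[n]^D$ uniformly. The player visits the information sets $i_1,\dots,i_D$, takes actions $\sigma\in\{\pm1\}^D$, and receives $\rho(i,\sigma)\in[-1,1]$. Indices may repeat, so the player is absentminded.

A behavioral strategy is a vector $x\in[-1,1]^n$ of mean actions. Its utility is
$$u_\rho(x)=n^{-D}\sum_{i,\sigma}\rho(i,\sigma)\Pi_{i,\sigma}(x),\qquad \Pi_{i,\sigma}(x)=\prod_{t=1}^D\frac{1+\sigma_tx_{i_t}}2 .$$
Up to scaling, these are all the polynomials of degree at most $D$.

A *spectrahedron of size $N$* is a set $\mathcal S=\{\xi:\mathcal L(\xi)\succeq0\}$, where $\mathcal L$ is an affine map into the real symmetric $N\times N$ matrices. Its affine images are *spectrahedral shadows of size $N$*.

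An *$\varepsilon$-accurate relaxation* of $\Gamma_{n,D}$ consists of a spectrahedron $\mathcal S$, points $\xi_x\in\mathcal S$, and affine functions $w_\rho$, such that for all $x$ and $\rho$,
$$w_\rho(\xi_x)=u_\rho(x),\qquad \sup_{\mathcal S}w_\rho\le\max u_\rho+\varepsilon .$$
This is the standard model of extension complexity [LRS]. The maps $x\mapsto\xi_x$ and $\rho\mapsto w_\rho$ are arbitrary. Let $s_{n,D}(\varepsilon)$ be the least size of such a relaxation.

### Previous results

**The SOS hierarchy.** [ZSV] prove asymptotic convergence, and exactness at level $n+1$ of a vertex-restricted hierarchy when there is no absentmindedness. On the cube, the level-$k$ error is $O(\log^3k/k^2)$ [GdKV] and can be $\Omega(k^{-8})$ [BS]. A recent Lean-certified announcement [B+] gives the sharp rate $\Theta(k^{-4})$. Hence $s_{n,D}(\varepsilon)=O_{n,D}(\varepsilon^{-n/4})$. The lower bounds in this line of work apply only to the hierarchy.

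**Exact representations.** Scheiderer [S] proved that cones of nonnegative forms are not spectrahedral shadows outside Hilbert's cases. Fawzi [F] proved the analogue for separable states. These theorems give no rate of approximation.

**Growing dimension.** Lee, Raghavendra and Steurer [LRS] proved a $2^{\Omega(n^{2/13})}$ lower bound for the cut polytope. Exponential bounds for constraint satisfaction problems have now been announced [E]. Bounds for separable states in growing dimension appear in [HNW, GHR]. A problem on $n$ Boolean variables has an exact formulation of size $2^n$, so its complexity stays bounded as $\varepsilon\to0$.

To our knowledge, no rate in $\varepsilon$ was known for general relaxations in fixed dimension. In particular, size $\mathrm{polylog}(1/\varepsilon)$ had not been excluded. Such savings do occur elsewhere: lifting reduces polyhedral approximations of the ball from size $\varepsilon^{-(n-1)/2}$ to $O(n\log(1/\varepsilon))$ [BN].

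### New results

**Theorem 1 (dichotomy).** There is an absolute constant $c>0$ such that the following hold for $0<\varepsilon<1$.

(a) If $D\ge4$ and $n\ge49$, then
$$\Big(\frac{c}{n^4\varepsilon}\Big)^{n/16-3}-1\ \le\ s_{n,D}(\varepsilon)\ \le\ \Big(\frac{C_D}{\varepsilon}\Big)^{n/2}.$$

(b) If $D\le3$, then $s_{n,D}(\varepsilon)\le C_n\log^n(2/\varepsilon)$.

Combine (a) with [B+]. For fixed $D\ge4$ and $n\ge49$, the hierarchy reaches accuracy $\varepsilon$ at size $O\big(s_{n,D}(\varepsilon)^{4n/(n-48)}\big)$. So **it is polynomially optimal among all semidefinite relaxations**. At $\varepsilon=n^{-5}$, the optimal size is $2^{\Theta(n\log n)}$.

For $D=2,3$, part (b) is exponentially better than the basic hierarchy, which uses the constraints $1\pm x_i\ge0$. Indeed, substituting $x_i=1-2z_i^2$ turns a certificate for $(1+x_1)(1+x_2)+\varepsilon$ into one for the example of [BS]. That example requires level $\Omega(\varepsilon^{-1/8})$.

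**Theorem 2.** Let $n\ge49$, and let $K$ be a spectrahedral shadow of size $N$. Then $N+3\ge(c/(n^4\varepsilon))^{n/16-3}$ in each of the following cases.

(a) $K$ consists of nonnegative quartic forms on $\mathbb R^n$, and contains $p+\varepsilon\|p\|\,|x|_2^4$ for every nonnegative quartic form $p$. Here $\|p\|$ is the maximum of $p$ on the unit sphere.

(b) $K$ contains all separable states on $\mathbb C^n\otimes\mathbb C^n$, and each element of $K$ is within $\varepsilon$ of a separable state in trace norm.

These lower bounds come from one estimate. The *psd rank* $\operatorname{rk}_{\rm psd}M$ of a nonnegative function $M(x,y)$ is the least $N$ such that $M(x,y)=\operatorname{Tr}(A(x)B(y))$ for positive semidefinite (psd) $N\times N$ matrices $A(x),B(y)$.

**Theorem 3.** Let $f$ be a nonnegative quartic form on $\mathbb R^d$ that is not a sum of squares. For $n\ge2$ and $0<\tau\le1$, put
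$$M_\tau(x,Y)=f(Yx)+\tau,\qquad x\in[-1,1]^n,\quad Y\in[-1,1]^{d\times n}.$$
Then
$$\operatorname{rk}_{\rm psd}M_\tau\ \ge\ C_f^{-n}\,\tau^{-(\lfloor n/2\rfloor-2d-8)/8}.$$

The method also gives a short proof for games without absentmindedness. In view of [E], we claim no priority for this last statement.

**Theorem 4.** Let $2\le D\le n$, and modify $\Gamma_{n,D}$ so that chance draws distinct indices. For $0\le\varepsilon\le c/n^2$, the least size of an $\varepsilon$-accurate relaxation is $2^{\Theta(n)}$.

### Idea of the lower bound

Write $Yx=Y_1x_1+Y_2x_2$, and fix $Y_1$ and $x_2$ at random. Average $A$ over the level sets of $x_1\mapsto Y_1x_1$, and average $B$ over those of $Y_2\mapsto Y_2x_2$. This produces an approximate factorization of $f(\alpha+\beta)$. If $N$ is small, both factors are nearly band-limited. Our main step shows, independently of the matrix size, that two smooth factors force $f$ to be a sum of squares.

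Extracting a sum of squares from a Taylor expansion is Scheiderer's idea [S]. The complementary conditioning and the spectral bound for inner products are standard tools in communication complexity.

## 2. Three standard lemmas

**Lemma 5** (see [GPT]). Let $\mathcal S\neq\emptyset$ be a spectrahedron of size $N$. Consider the function $(\xi,\ell)\mapsto\ell(\xi)$, where $\xi\in\mathcal S$ and $\ell$ is affine and nonnegative on $\mathcal S$. Its psd rank is at most $N+1$.

*Proof.* Restrict $\mathcal L$ to the affine hull of $\mathcal S$, and compress it to its range at a relative interior point. The resulting description of $\mathcal S$ is strictly feasible. Semidefinite duality gives $\ell(\xi)=\operatorname{Tr}(\mathcal L(\xi)B_\ell)+c_\ell$ on $\mathcal S$, with $B_\ell\succeq0$ and $c_\ell\ge0$. ∎

The next lemma is a rescaling in the spirit of [BDP].

**Lemma 6.** Let $M$ be continuous on a product of two compact metric spaces, with $0<M\le M^*$ and psd rank $N<\infty$. Then $M$ has a Borel measurable factorization of size $N$ with
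$$\operatorname{Tr}A(x),\ \operatorname{Tr}B(y)\le W:=\sqrt{NM^*}.$$

*Proof.* In a minimal factorization, neither family has a common nonzero kernel vector. So some finite average of the $B(y)$ is positive definite, which implies that the $A(x)$ are bounded. Likewise, the closed convex hull of the $A(x)$ contains a positive definite matrix.

Choose $\bar A$ of maximal determinant in that hull. By a congruence of $A$ and the inverse congruence of $B$, assume $\bar A=I$. Differentiating $\det((1-t)I+tA(x))$ at $t=0$ gives $\operatorname{Tr}A(x)\le N$. Also $\operatorname{Tr}B(y)=\operatorname{Tr}(\bar AB(y))\le M^*$. Now multiply $A$ by $W/N$ and $B$ by $N/W$.

For measurability, consider the pairs $(x,A')$ with $A'\succeq0$, $\operatorname{Tr}A'\le W$, and $\operatorname{Tr}(A'B(y))=M(x,y)$ for all $y$. They form a compact set with nonempty fibres, which therefore has a Borel selection. Replace $A$ by this selection, and then do the same for $B$. ∎

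**Lemma 7.** Let $\xi,\upsilon$ be independent random variables. Suppose that a bounded kernel $\chi$ defines an operator $g\mapsto\mathbb E_\xi[g(\xi)\chi(\xi,\cdot)]$ of norm at most $\kappa$ between their $L^2$ spaces. For $m$ independent copies and any bounded measurable matrix-valued $U$,
$$\mathbb E_{\upsilon}\Big\|\mathbb E_{\xi}\Big[U(\xi_1,\dots,\xi_m)\prod_{i=1}^m\chi(\xi_i,\upsilon_i)\Big]\Big\|_F\le\kappa^m\sup\|U\|_F .$$
The same holds with the roles of $\xi$ and $\upsilon$ exchanged.

*Proof.* The $m$-th tensor power of the operator has norm at most $\kappa^m$, and so does its transpose. Apply this to each entry of $U$, sum the squares, and use Cauchy–Schwarz. ∎

## 3. Band-limited factorizations

On $\mathbb R^d$, $\|\cdot\|$ denotes the maximum norm. For $\gamma\in\mathbb N^d$, put $|\gamma|=\sum_j\gamma_j$, and let $\Delta^\gamma$ be the corresponding iterated forward difference. For a finitely supported scalar or matrix function $a$ on $\mathbb Z^d$, put
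$$\hat a(\theta)=\sum_\alpha a(\alpha)e^{-i\langle\theta,\alpha\rangle},\qquad
\operatorname{tail}_h(a)=(2\pi)^{-d}\int_{h\le\|\theta\|\le\pi}\|\hat a(\theta)\|_F\,d\theta .$$

Let $\varphi$ be a real polynomial of degree $2k\ge2$ on $\mathbb R^d$, and let $\Omega=\{s\in\mathbb N^d:|s|\le2k\}$. Call $\varphi$ *obstructed* if there is no decomposition $\varphi=\varphi_1+\varphi_2$ in which

- $\varphi_1$ is a sum of squares of polynomials of degree at most $k$, and
- $\varphi_2$ has degree at most $2k-1$ and is nonnegative on $\Omega$.

We use two examples.

1. A quartic form that is not a sum of squares is obstructed. Otherwise it would equal the quartic part of $\varphi_1$, which is a sum of squares.
2. The polynomial $s(s-1)$ is obstructed. The affine function $\varphi_2$ would vanish at $0$ and $1$, so $\varphi_1=s(s-1)$, which is negative at $1/2$.

**Proposition 8.** For every obstructed $\varphi$ there are $h,\eta\in(0,1]$ with the following property. Let $N\ge1$ and $W\ge\sqrt N$. Let $a,b$ be finitely supported maps from $\mathbb Z^d$ to the psd $N\times N$ matrices. Let $p,q:\mathbb Z^d\to[0,1]$ be finitely supported, with $p(0)=q(0)=1$. Then the following cannot all hold:

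(i) $|\operatorname{Tr}(a(\alpha)b(\beta))-p(\alpha)q(\beta)\varphi(\alpha+\beta)|\le\eta(1+\|\alpha+\beta\|)^{2k}$ for all $\alpha,\beta$.

(ii) $\operatorname{Tr}a(\alpha)\le W$ and $\operatorname{Tr}b(\beta)\le W$ for all $\alpha,\beta$.

(iii) $\operatorname{tail}_h(a),\operatorname{tail}_h(b)\le h^{2k}/W$ and $\operatorname{tail}_h(p),\operatorname{tail}_h(q)\le h^{2k}$.

*Proof.* Assume (i)–(iii). Throughout, $c,C>0$ depend only on $\varphi$, and $C_\delta$ may also depend on a parameter $\delta\in(0,1)$. None of them depends on $N$, $W$, $h$ or $\eta$.

**Step 1: difference bounds in the psd order.** Fix a smooth even function $w:\mathbb R^d\to[0,1]$ that equals $1$ for $\|\theta\|\le1$ and vanishes for $\|\theta\|\ge2$. Its inverse Fourier transform $K$ is a real Schwartz function. Put
$$a^\flat(\alpha)=(2\pi)^{-d}\int w(\theta/h)\hat a(\theta)e^{i\langle\theta,\alpha\rangle}d\theta=h^d\sum_{\alpha'}K(h(\alpha-\alpha'))\,a(\alpha').$$
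Since $2h<\pi$, Fourier inversion and (iii) give $\|a(\alpha)-a^\flat(\alpha)\|_F\le h^{2k}/W$.

Define
$$\mathcal B=\{\alpha\in\mathbb Z^d:\|\alpha\|\le(2+2k)/h\},\qquad \omega(\alpha)=(1+h\|\alpha\|)^{-d-2k-1}.$$
Let $\alpha\in\mathcal B$ and $|\gamma|\le2k$. The difference $\Delta^\gamma_\alpha K(h(\alpha-\alpha'))$ is $h^{|\gamma|}$ times an average of $\partial^\gamma K$ over points within distance $C$ of $-h\alpha'$. So its absolute value is at most $Ch^{|\gamma|}\omega(\alpha')$.

Every $a(\alpha')$ is psd, and the same argument applies to $b$. Therefore
$$\pm\Delta^\gamma a(\alpha)\preceq h^{|\gamma|}P,\qquad \pm\Delta^\gamma b(\alpha)\preceq h^{|\gamma|}Q\qquad(\alpha\in\mathcal B,\ |\gamma|\le2k),\tag{1}$$
where
$$P=P_0+4^kW^{-1}I,\qquad P_0=Ch^d\sum_\alpha\omega(\alpha)a(\alpha),$$
and $Q,Q_0$ are defined in the same way from $b$. Applied to the scalar functions $p,q\le1$, the argument gives
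$$|\Delta^\gamma p|,\ |\Delta^\gamma q|\le Ch\quad\text{on }\mathcal B\qquad(|\gamma|=1).\tag{2}$$

By (i),
$$\operatorname{Tr}(a(\alpha)b(\beta))\le Ch^{-2k}(1+h\|\alpha\|)^{2k}(1+h\|\beta\|)^{2k}.$$
Since $h^d\sum_\alpha(1+h\|\alpha\|)^{-d-1}\le C$, it follows that $\operatorname{Tr}(P_0Q_0)\le Ch^{-2k}$. By (ii), $\operatorname{Tr}P_0$ and $\operatorname{Tr}Q_0$ are at most $CW$. Together with $N\le W^2$, this gives $\operatorname{Tr}(PQ)\le Ch^{-2k}$.

We no longer need (ii) or (iii). Replace $a$, $b$, $Q$ by $P^{-1/2}aP^{-1/2}$, $P^{1/2}bP^{1/2}$, $P^{1/2}QP^{1/2}$. Then (i) is unchanged, and (1) holds with
$$P=I,\qquad\operatorname{Tr}Q\le Ch^{-2k}.\tag{3}$$

**Step 2: a local average of the factorization.** Put $\tilde a(\alpha)=w(h\alpha)a(\alpha)$. This function is supported in $\|\alpha\|\le2/h$ and satisfies $0\preceq\tilde a\preceq I$. By (1), (3) and the discrete product rule,
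$$\|\Delta^\gamma\tilde a\|_{\rm op}\le Ch^{|\gamma|}\quad\text{on }\mathbb Z^d\qquad(|\gamma|\le2k).\tag{4}$$

Define
$$F(s)=h^d\sum_\alpha\operatorname{Tr}(\tilde a(\alpha)b(s-\alpha)),\qquad Z(s)=h^d\sum_\alpha w(h\alpha)p(\alpha)q(s-\alpha).$$
For $s\in\Omega$, (i) gives $|F(s)-Z(s)\varphi(s)|\le C\eta$, and (2) gives $|Z(s)-Z(0)|\le Ch$.

By (2) again, $p(\alpha)$ and $q(-\alpha)$ are at least $1/2$ when $\|\alpha\|\le c/h$. There are at least $(c/h)^d$ such lattice points. Hence
$$c\le Z(0)\le C,\qquad |F-Z(0)\varphi|\le C(\eta+h)\quad\text{on }\Omega.\tag{5}$$

**Step 3: splitting $F$ into a smooth square and a flat remainder.** Choose a polynomial $r$, depending only on $\delta$, with
$$r(0)=0,\qquad 0\le t-r(t)^2\le\delta\quad(0\le t\le1).$$
For example, the iterates $r_0=0$, $r_{j+1}=r_j+(t-r_j^2)/2$ increase uniformly to $\sqrt t$ on $[0,1]$.

Put $g=r(\tilde a)$ and $e=\tilde a-g^2$. Both vanish wherever $\tilde a$ does, and $0\preceq e\preceq\delta I$. Applying the product rule and (4) to each power of $\tilde a$ gives
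$$\|\Delta^\gamma g\|_{\rm op}\le C_\delta h^{|\gamma|}\qquad(|\gamma|\le2k).$$

Define a Euclidean vector $G(s)$, with the Frobenius norm on each component, and a scalar $H(s)$:
$$G(s)=\big(h^{d/2}g(s-\beta)\,b(\beta)^{1/2}\big)_{\beta},\qquad H(s)=h^d\sum_\alpha\operatorname{Tr}(e(\alpha)b(s-\alpha)).$$
Then
$$F(s)=|G(s)|_2^2+H(s),\qquad H(s)\ge0.\tag{6}$$

In $G$, differences in $s$ fall on $g$. In $H$, they fall on $b$. This is where we use the smoothness of both factors.

Let $|\gamma|\le2k$. Only indices $\beta\in\mathcal B$ contribute to $\Delta^\gamma G(0)$. There are at most $Ch^{-d}$ of them, and $b(\beta)\preceq Q$ for each. By (3),
$$|\Delta^\gamma G(0)|_2^2\le C_\delta h^{2|\gamma|}\operatorname{Tr}Q\le C_\delta h^{2|\gamma|-2k}.\tag{7}$$
Since $e$ is psd, (1) and (3) also give
$$|\Delta^\gamma H(0)|\le h^{d+|\gamma|}\sum_\alpha\operatorname{Tr}(e(\alpha)Q)\le C\delta\,h^{|\gamma|-2k}.\tag{8}$$
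The constant $C$ in (8) does not depend on $\delta$.

**Step 4: interpolation.** For $s\in\Omega$, Newton's formula gives
$$G(s)=\sum_{|\gamma|\le2k}\binom s\gamma\Delta^\gamma G(0).$$
Let $T$ be the vector polynomial formed by the terms with $|\gamma|\le k$. By (7), $|G-T|_2\le C_\delta h$ on $\Omega$. By (5) and (6), $|G|_2\le C$ there. So the sum of squares $\varphi_1=|T|_2^2$ is within $C_\delta h$ of $|G|_2^2$ on $\Omega$.

Similarly, by (8), $H$ is within $C\delta$ on $\Omega$ of its Newton polynomial of degree $2k-1$. Add $C\delta$ to that polynomial to obtain $\varphi_2$. Since $H\ge0$, we have $\varphi_2\ge0$ on $\Omega$. By (5) and (6),
$$\max_\Omega\Big|\varphi-\frac{\varphi_1+\varphi_2}{Z(0)}\Big|\le C(\eta+\delta)+C_\delta h.\tag{9}$$

Restriction to $\Omega$ is a linear isomorphism from the polynomials of degree at most $2k$ onto $\mathbb R^\Omega$. The admissible $\varphi_1$ and the admissible $\varphi_2$ form two closed cones in the nonnegative orthant, so their sum is closed. As $\varphi$ is obstructed, it has positive distance from this sum. Choosing first $\delta$ small, and then $h$ and $\eta$ small, contradicts (9). ∎

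## 4. Proof of Theorem 3

Constants in this section depend only on $f$. Take $h,\eta$ from Proposition 8 with $\varphi=f$ and $k=2$. Choose $\eta_1\in(0,1]$ so small that
$$|f(s')+\eta_1-f(s)|\le\eta(1+\|s\|)^4\quad\text{whenever }\|s'-s\|\le2\eta_1.\tag{10}$$

For $\tau>\eta_1$ the theorem is trivial if $C_f$ is large. So write $\tau=\eta_1\lambda^{-4}$ with $\lambda\ge1$. Setting one coordinate to zero if necessary, assume $n=2m$.

Let $N$ be the psd rank, which we may assume finite. Lemma 6, applied to $\lambda^4M_\tau$, gives
$$f(\lambda Yx)+\eta_1=\operatorname{Tr}(A(x)B(Y)),\qquad \operatorname{Tr}A,\ \operatorname{Tr}B\le W,\qquad W^2=CN(\lambda m)^4\ge N.$$

**Averaging.** Split $x=(x_1,x_2)$ and $Y=(Y_1,Y_2)$ into halves. Put $S=\lambda Y_1x_1$ and $S'=\lambda Y_2x_2$. Let
$$\psi(z)=\prod_{j=1}^d(1-|z_j|/\eta_1)_+ .$$
All expectations below are uniform on the relevant cubes. For fixed $(Y_1,x_2)$, define
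$$a_0(\alpha)=\mathbb E_{x_1}[\psi(S-\alpha)A(x)],\qquad p_0(\alpha)=\mathbb E_{x_1}\psi(S-\alpha),$$
$$b_0(\beta)=\mathbb E_{Y_2}[\psi(S'-\beta)B(Y)],\qquad q_0(\beta)=\mathbb E_{Y_2}\psi(S'-\beta).$$

As functions on $\mathbb R^d$, both $p_0$ and $q_0$ are even. They are log-concave by Prékopa's theorem, which says that marginals of log-concave functions are log-concave. Hence both are maximal at $0$. Each has integral $\eta_1^d$ and support in $\|\alpha\|\le2\lambda m$, so
$$p_0(0),\ q_0(0)\ge\mu:=\Big(\frac{\eta_1}{4\lambda m}\Big)^d.$$

Now restrict to $\mathbb Z^d$, and put $(a,p)=(a_0,p_0)/p_0(0)$ and $(b,q)=(b_0,q_0)/q_0(0)$. Condition (ii) holds. Since $x_1$ and $Y_2$ are independent,
$$\operatorname{Tr}(a_0(\alpha)b_0(\beta))=\mathbb E\big[\psi(S-\alpha)\psi(S'-\beta)\big(f(S+S')+\eta_1\big)\big].$$
Thus (10) gives condition (i), for every choice of $(Y_1,x_2)$.

**High frequencies.** The Fourier transform $\hat\psi$ of $\psi$ on $\mathbb R^d$ is a positive multiple of a product of squared sinc functions. Poisson summation gives
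$$\sum_{\alpha\in\mathbb Z^d}\psi(S-\alpha)e^{-i\langle\theta,\alpha\rangle}=\sum_{\zeta\in\theta+2\pi\mathbb Z^d}\hat\psi(\zeta)e^{-i\langle\zeta,S\rangle}.\tag{11}$$
Taking $S=0$ shows that the nonnegative weights $\hat\psi(\zeta)$ sum to $1$. If $h\le\|\theta\|\le\pi$, then every $\zeta$ in the sum has $\|\zeta\|\ge h$.

Fix such a $\zeta$. Consider the kernel $\chi(\xi,\upsilon)=e^{-i\lambda\xi\langle\zeta,\upsilon\rangle}$, with $\xi$ uniform on $[-1,1]$ and $\upsilon$ uniform on $[-1,1]^d$. The random variable $\lambda\langle\zeta,\upsilon\rangle$ has density at most $1/(2\lambda h)$. By Plancherel's theorem,
$$\mathbb E_\upsilon\big|\mathbb E_\xi\, g(\xi)\chi(\xi,\upsilon)\big|^2\le\frac1{2\lambda h}\int_{\mathbb R}\Big|\frac12\int_{-1}^1g(\xi)e^{-i\xi t}d\xi\Big|^2dt=\frac{\pi}{2\lambda h}\,\mathbb E|g|^2 .$$
So Lemma 7 applies with $\kappa=(2/(\lambda h))^{1/2}$.

The function $e^{-i\langle\zeta,S\rangle}$ is a product of $m$ copies of this kernel, and $A$ does not depend on $Y_1$. By (11) and Lemma 7,
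$$\mathbb E_{Y_1}\|\hat a_0(\theta)\|_F\le\kappa^mW\quad\text{for every }x_2.$$
Likewise, $B$ does not depend on $x_2$, so
$$\mathbb E_{x_2}\|\hat b_0(\theta)\|_F\le\kappa^mW\quad\text{for every }Y_1.$$
The same bounds hold for $p_0$ and $q_0$, with $1$ in place of $W$. Integrating over $\theta$, we find a pair $(Y_1,x_2)$ such that
$$\frac{\operatorname{tail}_h(a_0)+\operatorname{tail}_h(b_0)}W+\operatorname{tail}_h(p_0)+\operatorname{tail}_h(q_0)\le4\kappa^m.\tag{12}$$

**Conclusion.** If $4\kappa^mW^2\le\mu h^4$, then (iii) holds for this pair, contradicting Proposition 8. Hence $W^2>\mu h^4/(4\kappa^m)$, and so
$$N\ge c\,(\lambda m)^{-d-4}(\lambda h/2)^{m/2}\ge C^{-m}\lambda^{m/2-d-4}.$$
Substituting $\lambda=(\eta_1/\tau)^{1/4}$ proves the theorem. ∎

## 5. Lower bounds for games, forms and states

Suppose $d\le6$ and $n\ge49$. The exponent in Theorem 3 is then at least $n/16-3$, which is at least $n/784$. So the factor $C_f^{-n}$ can be absorbed into the base:
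$$\operatorname{rk}_{\rm psd}M_\tau\ge(c_f/\tau)^{n/16-3}\qquad\text{for all }\tau>0.\tag{13}$$

We use two classical forms that are nonnegative but not sums of squares. The first is due to Choi and Lam [CL], and the second to Choi [C]:
$$f_4(s)=s_1^4+s_2^2s_3^2+s_3^2s_4^2+s_4^2s_2^2-4s_1s_2s_3s_4,$$
$$f_6(u,v)=2\sum_{i\in\mathbb Z/3}u_i^2(v_i^2+v_{i+1}^2)-\Big(\sum_{i\in\mathbb Z/3}u_iv_i\Big)^2 .$$

**Lower bound in Theorem 1(a).** Expand
$$f_4(Yx)=\sum_{i\in[n]^4}T_i\,x_{i_1}x_{i_2}x_{i_3}x_{i_4},\qquad |T_i|\le8.$$
Use the payoffs $\rho(i,\sigma)=-T_{i_1i_2i_3i_4}\sigma_1\sigma_2\sigma_3\sigma_4/8$. A behavioral strategy randomizes independently at each visit, so
$$u_\rho(x)=-f_4(Yx)/(8n^4)\le0.$$
In an $\varepsilon$-accurate relaxation of size $N$, the function $\varepsilon-w_\rho$ is therefore nonnegative on $\mathcal S$. Lemma 5 gives $\operatorname{rk}_{\rm psd}M_{8n^4\varepsilon}\le N+1$. Apply (13). ∎

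**Proof of Theorem 2(a).** Put $p_Y(x)=f_4(Yx)$, so that $\|p_Y\|\le8n^2$. Evaluation at $x$ is a nonnegative linear function on $K$. By Lemma 5, the function $p_Y(x)+\varepsilon\|p_Y\|\,|x|_2^4$ has psd rank at most $N+1$.

For $x\in[-1,1]^n$, add the two nonnegative functions
$$\varepsilon(8n^2-\|p_Y\|)\,|x|_2^4\qquad\text{and}\qquad 8n^2\varepsilon\,(n^2-|x|_2^4).$$
Each has psd rank at most one, and the total is $M_{8n^4\varepsilon}$. Apply (13). ∎

**Proof of Theorem 2(b).** Let $E$ be the real symmetric operator on $\mathbb C^3\otimes\mathbb C^3$ with
$$\langle u\otimes v,E(u\otimes v)\rangle=2\sum_i|u_i|^2(|v_i|^2+|v_{i+1}|^2)-\Big|\sum_iu_iv_i\Big|^2 .$$
This is at least the value of $f_6$ at the coordinatewise moduli of $u$ and $v$, so it is nonnegative.

Split $Y\in[-1,1]^{6\times n}$ into blocks $Y',Y''$ of three rows, and put
$$E_Y=(Y'\otimes Y'')^{\mathsf T}E\,(Y'\otimes Y'').$$
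This operator has nonnegative expectation in every separable state, and $\|E_Y\|_{\rm op}\le Cn^2$. Hence $\varrho\mapsto\operatorname{Re}\operatorname{Tr}(E_Y\varrho)+Cn^2\varepsilon$ is nonnegative on $K$.

Evaluate this function at the pure product state with vector $x\otimes x/|x|_2^2$, and multiply by $|x|_2^4$. By Lemma 5, $f_6(Yx)+Cn^2\varepsilon|x|_2^4$ has psd rank at most $N+1$; at $x=0$ use the zero matrix. Add $Cn^2\varepsilon(n^2-|x|_2^4)$ and apply (13). ∎

## 6. Upper bounds

Both constructions use the following observation. Suppose a spectrahedron of size $N$ affinely parametrizes linear functionals $L$ on the polynomials of degree at most $D$, with two properties:

(U1) Every feasible $L$ satisfies $L(u)\le\max_{[-1,1]^n}u$ for all $u$.

(U2) For each $x\in[-1,1]^n$, some feasible $L$ satisfies $|L(\Pi_{i,\sigma})-\Pi_{i,\sigma}(x)|\le2^{-D}\varepsilon$ for all $i,\sigma$.

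Then $s_{n,D}(\varepsilon)\le N+2(2n)^D$. To see this, add variables $e_{i,\sigma}$ with $|e_{i,\sigma}|\le2^{-D}\varepsilon$, and use the objective
$$L(u_\rho)+n^{-D}\sum_{i,\sigma}\rho(i,\sigma)e_{i,\sigma}.$$

**Upper bound in Theorem 1(a).** Let $L$ range over the probability distributions on a product grid in the cube that contains the vertices and has mesh at most $t$. Property (U1) is clear.

Given $x$, round its coordinates to neighboring grid values, independently and without bias. Each $\Pi_{i,\sigma}$ depends on at most $D$ coordinates, so by Taylor's theorem its expectation changes by at most $C_Dt^2$. Taking $t=c_D\sqrt\varepsilon$ gives (U2), with total size at most $(C_D/\varepsilon)^{n/2}$. ∎

For cubics, a constant amount of room around a box already gives an exact certificate.

**Lemma 9.** For each $n$ there is an $R>\sqrt n$ such that every polynomial $f$ of degree at most $3$ that is nonnegative on $[-R,R]^n$ has the form
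$$f(z)=c_0(n-|z|_2^2)+\sum_{l=1}^n\big[(1+z_l)\sigma_l^+(z)+(1-z_l)\sigma_l^-(z)\big].$$
Here $c_0\ge0$, and each $\sigma_l^\pm$ is a sum of squares of affine functions.

*Proof.* Let $c_0\ge0$ be maximal such that $\tilde f=f-c_0(n-|z|_2^2)$ is nonnegative on the ball $|z|_2^2\le n$. By maximality, $\tilde f$ has a zero $a$ in this closed ball. Outside the ball $\tilde f\ge f$, so $\tilde f\ge0$ on all of $[-R,R]^n$.

Since $a$ is an interior minimizer,
$$\tilde f(a+v)=q(v)+g(v),$$
where $q$ is a psd quadratic form and $g$ is a cubic form. Put $R'=R-\sqrt n$. Evaluating at $\pm v$ with $|v|_2=R'$ and using homogeneity gives
$$|g(v)|\le q(v)\,|v|_2/R'\qquad\text{for all }v.\tag{14}$$

Choose orthonormal coordinates $t$ in which $q=\sum_i\mu_it_i^2$ with $\mu_1\ge\dots\ge\mu_n\ge0$. Write $g=\sum_{i\le j\le l}g_{ijl}t_it_jt_l$.

Fix $i\le j\le l$ and $\nu>0$. Consider the box on which $|t_p|\le(\mu_p+\nu)^{-1/2}$ for $p\in\{i,j,l\}$ and all other coordinates vanish. On this box, (14) gives
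$$|g|\le3\sqrt3\,(\mu_l+\nu)^{-1/2}/R'.$$
The coefficients of a cubic in at most three variables are bounded by an absolute constant times its supremum norm on the unit cube. Rescaling the box and letting $\nu\to0$ therefore gives
$$|g_{ijl}|\le C\sqrt{\mu_i\mu_j}/R'.$$

Group the monomials by their last factor $t_l$, and rotate back. This yields $g(v)=\sum_lv_lQ_l(v)$, with quadratic forms satisfying $|Q_l|\le C_nq/R'$.

With $v=z-a$ and $q_0=q-\sum_la_lQ_l$, we obtain
$$\tilde f(z)=q_0(v)+\sum_lz_lQ_l(v).$$
For $R$ large in terms of $n$, we have $q_0\ge q/2\ge n|Q_l|$. Take $\sigma_l^\pm=\frac12(q_0/n\pm Q_l)$, evaluated at $z-a$. ∎

**Proof of Theorem 1(b).** Put $\varepsilon'=\varepsilon/24$. The points $\pm(1-(1+1/R)^{-j})$, $j\ge0$, cut $(-1,1)$ into intervals whose $R$-fold dilates about their centers lie in $[-1,1]$. At most $O(R\log(2/\varepsilon))$ of them are needed to cover $[-1+\varepsilon',1-\varepsilon']$. Their products give $O_n(\log^n(2/\varepsilon))$ boxes $J$.

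For each $J$, let $z$ be the affine coordinates that identify $J$ with $[-1,1]^n$. Introduce a linear functional $L_J$ on the polynomials of degree at most $3$, subject to
$$L_J(n-|z|_2^2)\ge0,\qquad L_J\big((1\pm z_l)\ell^2\big)\ge0\quad\text{for all }l\text{ and all affine }\ell .$$
These are linear matrix inequalities of total size $2n(n+1)+1$. Put $L=\sum_JL_J$ and require $L(1)=1$.

Lemma 9, applied to $\max u-u$ in the coordinates of $J$, gives $L_J(\max u-u)\ge0$. Summing over $J$ proves (U1).

Evaluation at any point of any box $J$ is feasible. Every $x$ is within $\varepsilon'$, coordinatewise, of such a point. Moving to that point changes each $\Pi_{i,\sigma}$ by at most $3\varepsilon'\le2^{-D}\varepsilon$. This proves (U2). ∎

## 7. Proof of Theorem 4

Utilities are now multilinear. The simplex of distributions on the $2^n$ pure strategies is therefore an exact relaxation.

For the lower bound, put $m=4\lfloor n/8\rfloor$ and $\varphi(s)=s(s-1)$. Take $h,\eta$ from Proposition 8. Encode pure strategies by $z\in\{0,1\}^n$.

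Given $y\in\{0,1\}^{2m}$, let $t_i=z_iy_i-\frac14$ for $i\le2m$, and $t_i=0$ otherwise. When the first two information sets visited are $i$ and $j$, pay
$$-t_it_j-\frac{t_i^2-t_i}{n-1}\in[-1,1].$$
The utility of $z$ is $-\varphi(\sum_it_i)/(n(n-1))$. This is nonpositive because $\sum_it_i$ is an integer. By multilinearity, all strategies have nonpositive utility.

Suppose $\varepsilon\le\eta/n^2$. By Lemma 5, it suffices to bound below the psd rank $N$ of
$$\varphi(\langle z,y\rangle-m/2)+\eta,\qquad z,y\in\{0,1\}^{2m}.$$
Take a factorization from Lemma 6, with $W^2=4m^2N$. Split $z$ and $y$ into halves. For fixed $(y_1,z_2)$, put
$$a_0(\alpha)=\mathbb E_{z_1}\big[A(z)\,\mathbf 1\{\langle z_1,y_1\rangle=m/4+\alpha\}\big],$$
$$b_0(\beta)=\mathbb E_{y_2}\big[B(y)\,\mathbf 1\{\langle z_2,y_2\rangle=m/4+\beta\}\big].$$
Define $p_0,q_0$ in the same way, with $1$ in place of $A,B$.

On uniform bits, the kernel $e^{-i\theta\xi\upsilon}$ has operator norm $\cos(\theta/4)$ for $|\theta|\le\pi$. By Lemma 7, the left side of (12) has mean at most $4\kappa^m$, where now $\kappa=\cos(h/4)<1$.

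With probability at least $(m+1)^{-2}$, both $y_1$ and $z_2$ have Hamming weight $m/2$. Choose such a pair for which the left side of (12) is at most $4\kappa^m(m+1)^2$. Then $p_0$ and $q_0$ are centered binomial distributions. They are maximal at $0$, with value at least $1/(m+1)$.

After dividing by $p_0(0)$ and $q_0(0)$, conditions (i) and (ii) hold. So (iii) fails, which forces
$$4\kappa^m(m+1)^3W^2>h^2.$$
Hence $N\ge2^{\Omega(n)}$. ∎

## 8. Scope and open problems

The lower bounds concern relaxations whose feasible region does not depend on the payoffs. They cover the basic and vertex-restricted hierarchies of [ZSV]. They do not cover its KKT-based hierarchy, whose constraints involve the payoffs, and they are not running-time bounds for general algorithms.

For $D\ge4$, the optimal exponent of $1/\varepsilon$ lies between $n/16-3$ and the value $n/4$ from [B+]. We do not determine the constant. We also do not determine the least $n$ for which polylogarithmic size is impossible; Theorem 3 with $f_4$ shows that it is at most $34$.
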